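\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\bigO}{\mathcal O}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Painlev\'e II asymptotics and log-concavity for the longest increasing subsequence of a large random permutation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chen conjectured in 2008 that the number of permutations of $n$ letters whose longest increasing subsequence has length $k$ is log-concave in $k$. We prove this for all sufficiently large $n$, on the whole range of $k$. Near $k=2\sqrt n$, the margin in the inequality is of order $n^{-1/3}$ and is expressed through the Hastings-McLeod solution of the Painlev\'e II equation. The proof combines a Riemann-Hilbert analysis with a de-Poissonization argument that is accurate enough for second differences.
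\end{abstract}

\section{Introduction and statement of result}

Let $L_n$ be the length of the longest increasing subsequence of a uniformly distributed permutation of $\{1,\dots,n\}$, and write
\[
P_{n,k}=\mathbb P(L_n=k),\qquad Q_{n,k}=\mathbb P(L_n\le k).
\]
The study of these numbers goes back to Ulam. Baik, Deift, and Johansson \cite{BDJ} proved that
\begin{equation}\label{BDJ}
Q_{n,k}\to F(s)\qquad\mbox{if $n\to\infty$ and }\frac{k-2\sqrt n}{n^{1/6}}\to s\in\mathbb R,
\end{equation}
where $F$ is the Tracy-Widom distribution. Much less is known about the shape of the sequence $P_{n,1},\dots,P_{n,n}$. Chen \cite{Chen} conjectured that it is log-concave, which means that
\begin{equation}\label{Delta}
\Delta_{n,k}:=1-\frac{P_{n,k-1}P_{n,k+1}}{P_{n,k}^2}\ge0,\qquad 2\le k\le n-1.
\end{equation}

B\'ona, Lackner, and Sagan \cite{BLS} checked the conjecture for $n\le 50$ and proved analogues for permutations of restricted shape. Novak and Rhoades \cite{NR} proposed a strengthening in terms of Kronecker coefficients. The closest result to ours is due to Baslingker, Krishnapur, and Madiman \cite{BKM}. They proved log-concavity when $n$ is replaced by a Poisson random variable, and they proved that the density $F'$ is log-concave. In another direction, Bornemann \cite{Bo} obtained expansions refining (\ref{BDJ}), under a hypothesis on the complex zeros of the generating functions. To our knowledge, neither (\ref{Delta}) nor the unimodality of $P_{n,k}$ has been established for infinitely many $n$.

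\medskip

There are two obstacles to passing from the Poissonized model to fixed $n$. Near $k=2\sqrt n$, the quantity $\Delta_{n,k}$ is a third difference of $Q_{n,k}$ divided by a first difference, and the de-Poissonization by monotonicity \cite{J98} used in \cite{BDJ} does not resolve even first differences. Moreover, (\ref{Delta}) concerns every $k$. It includes both tails and all intermediate regimes, where the probabilities are extremely small.

\medskip

One step of our proof, in Section \ref{s3}, is modelled on the work of Claeys and Grava \cite{CG} on the leading edge of the oscillatory zone for the small dispersion KdV equation. There, a Riemann-Hilbert (RH) problem has a reflection coefficient of modulus essentially one and a phase with a cubic stationary point. The normalization is kept fixed at the edge, and the distance to the edge is absorbed in the parameter of a Painlev\'e II parametrix. The outcome is an amplitude of order $\e^{1/3}$ with a Hastings-McLeod profile. For permutations, the same situation occurs for a solution $x_k(t)$ of the discrete modified KdV equation, at the edge $k=2t$. We will show that this edge layer provides the margin in (\ref{Delta}) near $k=2\sqrt n$. It also provides the starting values for estimates on both sides of the edge.

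\medskip

Recall that the Hastings-McLeod solution \cite{HM} is the solution of
\begin{equation}\label{PII}
q''=sq+2q^3,\qquad q(s)\sim{\rm Ai}(s)\ \ (s\to+\infty),\qquad q(s)\sim\sqrt{-s/2}\ \ (s\to-\infty).
\end{equation}
It is smooth and positive on $\mathbb R$. With
\begin{equation}\label{p}
p(s)=\int_s^\infty q(\xi)^2d\xi=q'(s)^2-sq(s)^2-q(s)^4,
\end{equation}
the Tracy-Widom distribution satisfies $F'=pF$.

\subsection{Statement of result}

\begin{theorem}\label{main}
There exist $n_0$ and $c>0$ such that
\begin{equation}\label{main1}
\Delta_{n,k}\ge \frac ck\qquad\mbox{for all $n\ge n_0$ and all $2\le k\le n-1$.}
\end{equation}
In particular, Chen's conjecture holds for $n\ge n_0$. If $n\to\infty$ and $(k-2\sqrt n)/n^{1/6}\to s\in\mathbb R$, then
\begin{equation}\label{main2}
n^{1/3}\Delta_{n,k}\to\kappa(s):=q(s)^2+\frac{2q(s)q'(s)}{p(s)}+\frac{q(s)^4}{p(s)^2}=-(\log F')''(s),
\end{equation}
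and $\kappa(s)\ge q(s)^2>0$.
\end{theorem}

\begin{corollary}\label{cor}
For $n\ge n_0$, the distribution of $L_n$ is unimodal. Every mode equals $2\sqrt n+(s_*+o(1))n^{1/6}$, where $s_*$ is the unique maximizer of $F'$, and
\[
\lim_{n\to\infty}\ \max_{1\le k\le n}\left|n^{1/6}P_{n,k}-F'\left(\frac{k-2\sqrt n}{n^{1/6}}\right)\right|=0.
\]
\end{corollary}

\begin{remark}
The proof gives no numerical value for $n_0$. The conjecture therefore remains open for at most finitely many $n$, which we cannot list.
\end{remark}

\begin{remark}
The order $1/k$ in (\ref{main1}) is attained for $3\sqrt n\le k\le n/2$, see Proposition \ref{tail}.
\end{remark}

\begin{remark}
The Painlev\'e II parametrix for the present RH problem goes back to \cite{BDJ}, and Proposition \ref{edge} below is essentially contained in that paper. We derive it in the short form made possible by the construction of \cite{CK,CG}. Comparison arguments for the recurrence (\ref{dPII}) appear in \cite{DH}. Coefficient extraction at a saddle point goes back to Hayman \cite{Hay}, and its use for log-concavity to Odlyzko and Richmond \cite{OR}. The main new step is Proposition \ref{depo}. There we use a differential equation to continue estimates from real $t$ to a large complex disk, which removes the need for a hypothesis on zeros.
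\end{remark}

In Section \ref{s2} we introduce the generating functions, the coefficients $x_k(t)$, and their RH problem. Section \ref{s3} contains the analysis at the edge. In Section \ref{s4} we propagate its outcome to other values of $k$ and estimate the Poissonized version of $\Delta_{n,k}$. We return to fixed $n$ in Section \ref{s5}, for $k\le2\sqrt n+n^{1/5}$. The remaining values of $k$ are treated in Section \ref{s6}, where the proofs are completed. The letters $c,C$ denote positive constants that may change from line to line.

\section{Generating functions and RH problem for the recurrence coefficients}\label{s2}

\subsection{Toeplitz determinants}

Let $D_0=1$. For $k\ge1$, Gessel's formula \cite{Ge} can be written as
\begin{equation}\label{Gessel}
D_k(t):=\sum_{n\ge0}Q_{n,k}\frac{t^{2n}}{n!}=\int_{U(k)}e^{t\,{\rm tr}(U+U^*)}dU,
\end{equation}
where $dU$ is the Haar probability measure and $Q_{0,k}=1$. For $t>0$, $D_k(t)$ increases to $e^{t^2}$ as $k\to\infty$. We put
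\begin{equation}\label{GH}
G_k=D_k-D_{k-1}=\sum_{n\ge 1}P_{n,k}\frac{t^{2n}}{n!},\qquad y_k=\log\frac{D_k}{D_{k-1}},\qquad H_k=\frac{G_k}{D_k}=1-e^{-y_k}.
\end{equation}

Let $x_k(t)$ be the value at $0$ of the monic orthogonal polynomial of degree $k$ for the weight $e^{-t(z+1/z)}$ on the unit circle. Thus $x_0=1$ and $|x_k|<1$ for $k\ge1$. By Heine's formula,
\[
x_kD_k=\int_{U(k)}\det U\,e^{t\,{\rm tr}(U+U^*)}dU.
\]
The function $e^{t\,{\rm tr}U}$ is a positive combination of all the Schur polynomials $s_\lambda(U)$, these are orthonormal, and $s_\lambda(U)\det U$ is again one of them. Hence $x_k>0$ for $t>0$. The following identities hold for $k\ge1$, see \cite{PS,TW} and \cite[Chapter 3]{VA}:
\begin{align}
&D_{k-1}D_{k+1}=(1-x_k^2)D_k^2,\label{DD}\\
&\gamma_k:=\frac{x_{k-1}+x_{k+1}}{x_k}=\frac{k}{t(1-x_k^2)},\label{dPII}\\
&x_k'=(1-x_k^2)(x_{k-1}-x_{k+1}).\label{flow}
\end{align}
Equation (\ref{dPII}) is the discrete Painlev\'e II equation and (\ref{flow}) is the discrete modified KdV equation. From (\ref{DD}) we get $x_k\to0$ as $k\to\infty$, and
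\begin{equation}\label{ysum}
y_k=-\sum_{j\ge k}\log(1-x_j^2)\ge\sum_{j\ge k}x_j^2.
\end{equation}
By (\ref{dPII}) and (\ref{flow}), the pair $u=x_k$, $v=x_{k-1}$ solves the closed system
\begin{equation}\label{ODE}
u'=2(1-u^2)v-\frac ktu,\qquad v'=\frac{k-1}tv-2(1-v^2)u.
\end{equation}
We also have
\begin{equation}\label{Toda}
y_k'=2x_kx_{k-1},\qquad \left(t\frac d{dt}\right)^2\log D_k=4t^2(1-x_k^2).
\end{equation}
The first identity is clear for $k=1$, and follows for all $k$ by differentiating $y_k-y_{k+1}=-\log(1-x_k^2)$. Together with (\ref{ODE}) it gives $t(ty_k')'=4t^2(x_{k-1}^2-x_k^2)$, and the second identity follows by summation. Finally, we define
\begin{equation}\label{msigma}
m_k(t)=\frac t2(\log D_k)'(t)=\int_0^t2\tau(1-x_k(\tau)^2)d\tau,\qquad \sigma_k(t)^2=t^2(1-x_k(t)^2).
\end{equation}

\begin{proposition}\label{mono}
The coefficient $x_k(t)$ is non-increasing in $k$ and non-decreasing in $t>0$. For $k\ge1$ and $|\theta|\le\pi/2$,
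\begin{align}
&t^2-ty_k(t)\le m_k(t)\le t^2,\label{mbound}\\
&|D_k(te^{i\theta})|\le D_k(t\cos\theta)\le D_k(t)e^{-\sigma_k(t)^2\sin^2\theta}.\label{circle}
\end{align}
\end{proposition}
\begin{proof}
Suppose that $x_{i+1}>x_i$ for some $i$. Since $x_0=1$ and $x_k\to0$, there are a local minimum $j\ge 1$ and a local maximum $l>j$ with $x_j<x_l$. But (\ref{dPII}) gives $x_j^2\ge1-j/(2t)>1-l/(2t)\ge x_l^2$, a contradiction. Monotonicity in $t$ now follows from (\ref{flow}), and (\ref{mbound}) follows from (\ref{msigma}) and $2x_k^2\le y_k'$.

The first inequality in (\ref{circle}) holds because ${\rm tr}(U+U^*)$ is real. For the second one, (\ref{msigma}) gives $(\log D_k)'(\tau)\ge2\tau(1-x_k(t)^2)$ for $\tau\le t$. We integrate this from $t\cos\theta$ to $t$.
\end{proof}

\subsection{The RH problem}

Let $k\ge1$ and $\sigma_3={\rm diag}(1,-1)$, and orient the unit circle counterclockwise.

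\subsubsection*{RH problem for $Y$}
\begin{itemize}
\item[(a)] $Y$ is analytic off the unit circle, with continuous boundary values.
\item[(b)] $Y_+(z)=Y_-(z)\begin{pmatrix}1&z^{-k}e^{-t(z+1/z)}\\0&1\end{pmatrix}$ for $|z|=1$.
\item[(c)] $Y(z)=(I+\bigO(z^{-1}))z^{k\sigma_3}$ as $z\to\infty$.
\end{itemize}
The unique solution is built from the orthogonal polynomials \cite[Section 4]{BDJ}, and
\begin{equation}\label{Y0}
Y_{11}(0)=x_k,\qquad Y_{21}(0)=-D_{k-1}/D_k.
\end{equation}

\section{Asymptotic analysis of the RH problem near the edge $k=2t$}\label{s3}

In this section $t\to\infty$, and $s=(k-2t)/t^{1/3}$ stays in a compact subset of $\mathbb R$.

\subsection{Transformation $Y\mapsto T$}

We use the normalization that is appropriate at $k=2t$, whatever the sign of $s$:
\[
T(z)=Y(z)\left(z^{-k}e^{-t/z}\right)^{\sigma_3}\ \mbox{ for $|z|>1$},\qquad
T(z)=Y(z)\begin{pmatrix}0&-e^{-tz}\\e^{tz}&0\end{pmatrix}\ \mbox{ for $|z|<1$}.
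\]
Then $T(\infty)=I$. Writing $z=e^{i\theta}$, we find $T_+=T_-v_T$ on the unit circle, with
\[
v_T=\begin{pmatrix}1&-e^{2i\phi}\\e^{-2i\phi}&0\end{pmatrix},\qquad \phi(\theta)=t(\theta-\sin\theta)+\frac{k-2t}2\theta.
\]
As in \cite{CG}, the reflection coefficient is unimodular and the main part of the phase has a cubic stationary point. By (\ref{Y0}),
\begin{equation}\label{T0}
T_{12}(0)=-x_k,\qquad T_{22}(0)=1-H_k.
\end{equation}

\subsection{Opening of the lens $T\mapsto S$}

On a small disk $\mathcal V=\{|\theta|<\delta\}$, define a conformal map $\zeta$ and an analytic function $\hat s$ by
\[
\tfrac43\zeta(\theta)^3=t(\theta-\sin\theta),\qquad \zeta'(0)=\tfrac12t^{1/3},\qquad \hat s(\theta)\zeta(\theta)=\tfrac12(k-2t)\theta.
\]
Then $\phi=\frac43\zeta^3+\hat s\zeta$ and $\hat s(\theta)=s(1+\bigO(\theta^2))$.

Let $\Gamma_1$ consist of the rays $\arg\zeta=\pi/6$ and $\arg\zeta=5\pi/6$, and let $\Gamma_2=\overline{\Gamma_1}$. Both are oriented from left to right. The curve $\zeta^{-1}(\Gamma_1)$ leaves $\mathcal V$ at two points $\pm a+ib$. We complete it by the segment from $a+ib$ to $2\pi-a+ib$. In the $z$-plane this gives a counterclockwise loop $\Sigma_1$ inside the unit circle, through $z=1$. Let $\Sigma_2$ be its reflection in the unit circle. We have $v_T=v_2v_1$, where
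\[
v_1=\begin{pmatrix}1&-e^{2i\phi}\\0&1\end{pmatrix},\qquad v_2=\begin{pmatrix}1&0\\e^{-2i\phi}&1\end{pmatrix}.
\]
Set $S=Tv_1^{-1}$ between $\Sigma_1$ and the circle, $S=Tv_2$ between the circle and $\Sigma_2$, and $S=T$ elsewhere.

\subsubsection*{RH problem for $S$}
\begin{itemize}
\item[(a)] $S$ is analytic and bounded in $\mathbb C\setminus(\Sigma_1\cup\Sigma_2)$.
\item[(b)] $S_+=S_-v_j$ on $\Sigma_j$, for $j=1,2$.
\item[(c)] $S(\infty)=I$.
\end{itemize}
On the segment, $\Im(\theta-\sin\theta)=b-\cos(\Re\theta)\sinh b$ is at least its value at $a+ib$, which is positive. Hence $v_j=I+\bigO(e^{-ct})$ on $\Sigma_j\setminus\mathcal V$.

\subsection{Local parametrix near $z=1$}

\subsubsection*{RH problem for $\Phi$}
\begin{itemize}
\item[(a)] $\Phi(\cdot\,;s)$ is analytic and bounded in $\mathbb C\setminus(\Gamma_1\cup\Gamma_2)$.
\item[(b)] $\Phi_+=\Phi_-v_j$ on $\Gamma_j$, where $\phi$ is replaced by $\frac43\zeta^3+s\zeta$ in $v_j$.
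\item[(c)] $\Phi(\zeta;s)=I+\Phi_1(s)\zeta^{-1}+\bigO(\zeta^{-2})$ as $\zeta\to\infty$.
\end{itemize}
This is the Hastings-McLeod model problem \cite{FIKN}. In the notation of \cite{CG}, $\Phi$ is the inverse transpose of $\Psi e^{i(\frac43\zeta^3+s\zeta)\sigma_3}$. The solution exists and is analytic in $s$ in a complex neighborhood of $\mathbb R$. Condition (c) is uniform on compact subsets of this neighborhood, and
\[
\Phi_1(s)=\frac1{2i}\begin{pmatrix}-p(s)&q(s)\\-q(s)&p(s)\end{pmatrix}.
\]
If $\delta$ is small, $P(z)=\Phi(\zeta(\theta);\hat s(\theta))$ is therefore well defined in $\overline{\mathcal V}$, where it has the same jumps as $S$.

\subsection{Final transformation $S\mapsto R$}

Let $R=SP^{-1}$ in $\mathcal V$ and $R=S$ elsewhere. On $\partial\mathcal V$, oriented clockwise, the jump matrix of $R$ is $P=I+\Phi_1(\hat s)/\zeta+\bigO(t^{-2/3})$. Its other jump matrices are $I+\bigO(e^{-ct})$. The residue of $1/\zeta$ at $z=1$ is $2it^{-1/3}$, so that small norm theory \cite{De} gives
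\[
R(0)=I+\frac1{2\pi i}\oint_{\partial\mathcal V}\frac{\Phi_1(\hat s)}{\zeta}\frac{dz}z+\bigO(t^{-2/3})=I-2it^{-1/3}\Phi_1(s)+\bigO(t^{-2/3}).
\]

\begin{proposition}\label{edge}
As $t\to\infty$, uniformly for $s=(k-2t)/t^{1/3}$ in compact sets,
\begin{align*}
&x_k=t^{-1/3}q(s)+\bigO(t^{-2/3}),\qquad H_k=t^{-1/3}p(s)+\bigO(t^{-2/3}),\\
&x_k-x_{k-1}=t^{-2/3}q'(s)+\bigO(t^{-5/6}).
\end{align*}
\end{proposition}
\begin{proof}
The first line follows from $R(0)=T(0)$ and (\ref{T0}). By (\ref{dPII}), it implies that $x_{j+1}-2x_j+x_{j-1}=(\gamma_j-2)x_j=\bigO(1/t)$ for $j-2t=\bigO(t^{1/3})$. Thus $x_k-x_{k-1}=(x_{k+l}-x_k)/l+\bigO(l/t)$ with $l=\lfloor t^{1/6}\rfloor$, and this gives the second line.
\end{proof}

\section{Estimates for the Poissonized model}\label{s4}

\subsection{The recurrence coefficients away from the edge}

We write
\[
\omega_k=\frac{x_k}{x_{k-1}}\in(0,1],\qquad \e_k=\max\left\{t^{-1/3},\,|k/t-2|^{1/2}\right\},
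\]
so that
\begin{equation}\label{ric}
\gamma_k=\omega_k^{-1}+\omega_{k+1}.
\end{equation}
We will often use that $1/(\e_kt)\le\e_k^2$, and hence that $\e_j^2\le2\e_k^2$ for $|j-k|\le1/\e_k$.

\begin{proposition}\label{real}
For sufficiently large $t$, the following statements hold.
\begin{itemize}
\item[(i)] For $1\le k\le2t$ we have $|1-x_k^2-k/(2t)|\le Ct^{-2/3}$. Moreover, $2t(1-x_k^2)/k\to1$ as $t\to\infty$, uniformly in this range.
\item[(ii)] $x_k\le C\e_k$ for all $k$, and $x_k\ge c\e_k$ for $k\le2t$.
\item[(iii)] $\omega_k\ge1-C\e_k$ for all $k\ge1$.
\item[(iv)] $\omega_k\le1-c\min\{1,(k/t-2)^{1/2}\}$ for $k>2t$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $k_0=\lfloor2t\rfloor$. By Proposition \ref{edge}, there is a constant $M$ such that
\begin{equation}\label{seed}
M^{-1}t^{-2/3}\le x_{k_0}^2\le Mt^{-2/3}.
\end{equation}

(i) The sequence $b_j=(1-j/(2t)+Mt^{-2/3})^{1/2}$, $0\le j\le k_0$, is concave, and $x_j\le b_j$ at both endpoints. Suppose that $x_j/b_j$ has a maximum larger than $1$ at an interior index $j$. Then $\gamma_j\le(b_{j-1}+b_{j+1})/b_j\le2$, so $x_j^2\le1-j/(2t)<b_j^2$, a contradiction. Hence $x_k\le b_k$.

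For the opposite bound, let $l=\lceil t^{1/3}\rceil$, and let $j$ minimize $x_j/\sin(\pi(j-k)/l)$ over $k<j<k+l$. Then $\gamma_j\ge2\cos(\pi/l)$, and
\[
1-x_k^2\le1-x_j^2\le\frac{k+l}{2t\cos(\pi/l)}\le\frac k{2t}+Ct^{-2/3}.
\]
This proves the first claim, and also the second one along sequences where $k/t$ stays away from $0$. If $k/t\to0$, the first claim shows that $x_{k-1},x_k,x_{k+1}\to1$. Then $\gamma_k\to2$, which is the second claim.

(ii) This follows from (i), (\ref{seed}), and monotonicity in $k$.

(iii) We may assume that $\e=\e_k$ is small. For $k\le j\le k+1/\e$, (ii) and (\ref{dPII}) give $\gamma_j\le2+C_1\e^2$. By (\ref{ric}), the numbers $a_j=1-\omega_j\in[0,1)$ satisfy
\[
a_{j+1}\ge a_j+a_j^2-C_1\e^2
\]
for these $j$. Suppose that $a_k\ge K\e$, with $K>3$ and $K^2\ge2C_1$. By induction $a_{j+1}\ge a_j+a_j^2/2$, and so $1/a_{j+1}\le1/a_j-1/3$. After $\lfloor1/\e\rfloor+1$ steps $1/a_j$ would be negative, which is impossible.

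(iv) Let $\omega^*=\sup_{j\ge k}\omega_j\le1$. By (\ref{dPII}) and (\ref{ric}), $1/\omega_j\ge k/t-\omega^*$ for all $j\ge k$. Therefore $\omega^*+1/\omega^*\ge k/t$, which implies the claim.
\end{proof}

\subsection{The Poissonized ratio}

With $N_k=1/(e^{y_k}-1)$, it follows from (\ref{GH}) and (\ref{DD}) that, for $k\ge2$,
\begin{equation}\label{ratios}
\frac{G_{k+1}}{G_k}=e^{y_k}\left(1-x_k^2-x_k^2N_k\right),\qquad \frac{G_{k-1}}{G_k}=e^{-y_k}\left(1+x_{k-1}^2N_k\right).
\end{equation}
The Poissonized counterpart of $\Delta_{n,k}$ is thus
\begin{equation}\label{A}
A_k(t):=1-\frac{G_{k-1}G_{k+1}}{G_k^2}=x_k^2-(x_{k-1}^2-x_k^2)N_k+x_{k-1}^2x_k^2N_k(1+N_k).
\end{equation}
It is known \cite{BKM} that $A_k\ge0$ and $\kappa\ge0$. We need strictly positive lower bounds.

\begin{proposition}\label{kappa}
For all $s\in\mathbb R$ we have $\kappa(s)\ge q(s)^2$.
\end{proposition}
\begin{proof}
We have $\kappa=q^2-(\log p)''$, and the tail integral of a log-concave function is log-concave. It therefore suffices to prove that $h=(\log q)''\le0$. Put $g=q'/q$. By (\ref{PII}) and (\ref{p}),
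\[
h=s+2q^2-g^2=q^2-p/q^2<q^2,\qquad h''+2gh'=8q^2g^2+2h(2q^2-h).
\]
Hence $h$ has no positive local maximum. If $h(s_0)>0$, it follows that $h\ge h(s_0)$ on a half-line. Then $\log q$ grows at least quadratically on this half-line, which contradicts (\ref{PII}).
\end{proof}

\begin{proposition}\label{margin}
Let $t\to\infty$ and $k/t\to2$, and write $s_j=(j-2t)/t^{1/3}$.
\begin{itemize}
\item[(i)] If $s_k\to-\infty$, then eventually $A_k\ge c\e_k^2$.
\item[(ii)] If $s_k\to s\in\mathbb R$, then $t^{2/3}A_k\to\kappa(s)$.
\item[(iii)] If $s_k\to+\infty$, then eventually $A_k\ge c/t$.
\end{itemize}
\end{proposition}
\begin{proof}
Write $\e=\e_k$, which tends to $0$.

(i) Keep the terms with $j\le k+(2t-k)/2$ in (\ref{ysum}). By Proposition \ref{real}(ii), $1/N_k\ge y_k\ge c\e^4t$. By Proposition \ref{real}(iii), $x_{k-1}^2-x_k^2\le C\e x_k^2$. Thus (\ref{A}) gives $A_k\ge x_k^2(1-C/(\e^3t))$. Here $\e^3t=|s_k|^{3/2}\to\infty$ and $x_k\ge c\e$.

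(ii) Insert Proposition \ref{edge} and $N_k=1/H_k-1$ into (\ref{A}).

(iii) We first show that $\omega_j$ decreases at a definite rate for $j\ge k$. By (\ref{seed}) and Proposition \ref{real}(iv), $x_j\le Ct^{-1/3}e^{-cs_j}$. Together with Proposition \ref{real}(iii), this gives
\[
j(x_j^2-x_{j+1}^2)\le C(2+s_j)s_j^{1/2}e^{-2cs_j}\to0,\qquad\mbox{uniformly for $j\ge k$.}
\]
By (\ref{dPII}), it follows that $\gamma_{j+1}-\gamma_j\ge1/(2t)$ for all $j\ge k$. For $\delta_j=\omega_j-\omega_{j+1}$, (\ref{ric}) gives
\[
\delta_j=\omega_j\omega_{j+1}(\gamma_{j+1}-\gamma_j+\delta_{j+1}).
\]
Since $|\delta_j|\le1$ and $\sup_{j\ge k}\omega_j<1$, iteration shows that $\delta_j\ge0$. Consequently $\delta_j\ge\omega_j\omega_{j+1}/(2t)$.

The numbers $r_j=\omega_j^2/(1-x_j^2)$ are therefore decreasing for $j\ge k$. Using Proposition \ref{real} once more, we obtain
\begin{equation}\label{rj}
r_k\le1-c\e,\qquad r_k\cdots r_{k+i-1}\ge c,\qquad 1-\frac{r_{k+i}}{r_k}\ge\frac{ci}t\qquad(1\le i\le1/\e).
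\end{equation}
Now let $\beta_j=H_j-H_{j+1}$. By (\ref{DD}), $\beta_j=x_j^2D_j/D_{j+1}$ and $\beta_j/\beta_{j-1}=r_j$. Since $H_j\to0$ as $j\to\infty$, we have
\[
B_j:=H_j/\beta_j=1+r_{j+1}+r_{j+1}r_{j+2}+\cdots,\qquad H_{j+1}/H_j=1-1/B_j.
\]
By (\ref{rj}), $B_{k-1}\le C/\e$ and
\[
B_{k-1}-B_k=\sum_{i\ge1}r_k\cdots r_{k+i-1}\left(1-\frac{r_{k+i}}{r_k}\right)\ge\frac c{\e^2t}.
\]
Hence $1/B_k-1/B_{k-1}\ge c/t$, and
\[
1-A_k=(1-x_k^2)\frac{H_{k-1}H_{k+1}}{H_k^2}\le\frac{1-1/B_k}{1-1/B_{k-1}}\le1-\frac ct.\qedhere
\]
\end{proof}

\section{Asymptotics for $\Delta_{n,k}$ in the lower tail and near the edge}\label{s5}

In this section we consider a sequence of pairs $(n,k)$ with $n\to\infty$ and $2\le k\le2\sqrt n+n^{1/5}$. The function $m_k$ increases from $0$ to $\infty$, so we can define $t=t(n,k)$ by
\begin{equation}\label{saddle}
m_k(t)=n.
\end{equation}
By (\ref{mbound}) we have $t\ge\sqrt n$. Hence $t\to\infty$ and $k\le2t+t^{2/5}$.

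\subsection{The lower tail}

\begin{proposition}\label{left}
If $k/t\to\gamma\in[0,2)$, then $\liminf\Delta_{n,k}\ge1-\gamma/2$.
\end{proposition}
\begin{proof}
For $j\in\{k-1,k,k+1\}$, let $X_j$ be a random variable with
\[
\mathbb P(X_j=l)=\frac{Q_{l,j}\,t^{2l}}{l!\,D_j(t)},\qquad l\ge0.
\]
Its mean is $m_j(t)$. By (\ref{Toda}), the second derivative of $\log\mathbb Ee^{aX_j}$ with respect to $a$ is $\sigma_j(te^{a/2})^2$. By Proposition \ref{real}(i), this is $(1+o(1))jt/2$ whenever $a\to0$. In particular $\sigma_j\to\infty$, and the moment generating function of $(X_j-m_j)/\sigma_j$ tends to that of the standard normal law.

By (\ref{circle}), $|\mathbb Ee^{iaX_j}|\le e^{-\sigma_j^2\sin^2(a/2)}$ for $|a|\le\pi$. Fourier inversion and dominated convergence now give
\[
\sqrt{2\pi}\,\sigma_j\,\mathbb P(X_j=n)=e^{-(n-m_j)^2/(2\sigma_j^2)}+o(1).
\]
The right hand side is at most $1+o(1)$, and by (\ref{saddle}) it equals $1+o(1)$ for $j=k$. Therefore
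\[
\frac{Q_{n,k-1}Q_{n,k+1}}{Q_{n,k}^2}\le(1+o(1))\frac{(1-x_k^2)\sigma_k^2}{\sigma_{k-1}\sigma_{k+1}}=(1+o(1))\frac k{2t}\,\frac k{\sqrt{k^2-1}}\to\frac\gamma2.
\]
Similarly $Q_{n,k-1}/Q_{n,k}\le Ce^{-y_k}$, which tends to $0$ by (\ref{ysum}) and Proposition \ref{real}(i). Thus $P_{n,k}\sim Q_{n,k}$. Since $P_{n,k\pm1}\le Q_{n,k\pm1}$, the result follows.
\end{proof}

\subsection{De-Poissonization near the edge}

\begin{proposition}\label{depo}
If $k/t\to2$, then $\Delta_{n,k}=A_k(t)+\bigO(\e_k^4)$ and $P_{n,k}/Q_{n,k}\sim H_k(t)$.
\end{proposition}
\begin{proof}
Write $\e=\e_k$ and $x=x_k(t)$, so that $\e\to0$ and $x\le C\e$.

\medskip\noindent{\em Step 1: continuation to a complex disk.}
Let $u=x_k(\tau)$ and $v=x_{k-1}(\tau)$. The system (\ref{ODE}) is equivalent to
\begin{align*}
&u'=2(v-u)+(2-k/\tau)u-2u^2v,\\
&(v-u)'=(k/\tau-2)(u+v)-v/\tau+2uv(u+v).
\end{align*}
For complex $\tau$ with $|\tau-t|\le1/\e$, both $k/\tau-2$ and $1/\tau$ are $\bigO(\e^2)$. Take $u/x$ and $(v-u)/(\e x)$ as unknowns and $\e(\tau-t)$ as the variable. We obtain a polynomial system whose coefficients are analytic and uniformly bounded in the unit disk. Its initial values are bounded, by Proposition \ref{real}(iii). By Cauchy's existence theorem, there is a constant $c_1>0$ such that $u$ and $v$ are analytic in $\mathcal D=\{|\tau-t|\le c_1/\e\}$, with
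\begin{equation}\label{uv}
u,v=\bigO(x),\qquad v-u=\bigO(\e x).
\end{equation}
By (\ref{Toda}), $y_k$ and $\log D_k$ extend analytically to $\mathcal D$ as well.

Proposition \ref{real}(iii) gives $x_j(t)\ge cx$ for $k\le j\le k+1/\e$. Hence $y_k(t)\ge cx^2/\e$ by (\ref{ysum}), and
\begin{equation}\label{dy}
|y_k(\tau)-y_k(t)|\le Cx^2|\tau-t|\le C\e|\tau-t|\min\{y_k(t),\e\},\qquad\tau\in\mathcal D.
\end{equation}
After decreasing $c_1$, we have $\Re y_k(\tau)\ge y_k(t)/2$ in $\mathcal D$. So $G_k$ has no zeros in $\mathcal D$, and
\begin{equation}\label{Nk}
|N_k(\tau)|\le2/y_k(t)\le C\e/x^2.
\end{equation}
For $d\in\{-1,0,1\}$, let $f_d(\tau)=e^{-dy_k(t)}G_{k+d}(\tau)/G_k(\tau)$. Insert (\ref{uv})--(\ref{Nk}) into (\ref{ratios}) and (\ref{A}). This gives $f_{\pm1}=1+\bigO(\e)$ and $f_1f_{-1}=1+\bigO(\e^2)$. Consequently
\begin{equation}\label{f}
f_{\pm1}=1+\bigO(\e),\qquad f_1+f_{-1}=2+\bigO(\e^2),\qquad\mbox{uniformly in $\mathcal D$.}
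\end{equation}

\medskip\noindent{\em Step 2: the Cauchy integral.}
Put $\tau=te^{i\xi/t}$. By (\ref{GH}),
\[
P_{n,j}=\frac{n!}{\pi t^{2n+1}}\int_{-\pi t/2}^{\pi t/2}G_j(\tau)e^{-2in\xi/t}d\xi.
\]
Let $J$ be the interval $|\xi|\le c_1/(2\e)$, and define
\[
W(\xi)=\frac{D_k(\tau)e^{-2in\xi/t}}{D_k(t)}\cdot\frac{H_k(\tau)}{H_k(t)},\qquad\xi\in J.
\]
By (\ref{saddle}), the logarithm of the first factor vanishes at $\xi=0$ together with its derivative. By (\ref{Toda}), its second derivative is $-4(\tau/t)^2(1-u^2)=-4+\bigO(\e^2)$. The second factor equals $1+N_k(t)(1-e^{y_k(t)-y_k(\tau)})$, which is $1+\bigO(\e|\xi|)$ by (\ref{dy}). Therefore
\begin{equation}\label{W}
W(\xi)=e^{-2\xi^2}+\bigO(\e e^{-\xi^2}),\qquad\xi\in J.
\end{equation}

Outside $J$ we use (\ref{circle}). Since $D_{k+d}(t)\le e^{dy_k(t)}D_k(t)$ and $H_k(t)\ge x^2$, we get
\[
|G_{k+d}(\tau)|\le2D_{k+d}(t\cos(\xi/t))\le2x^{-2}e^{dy_k(t)}G_k(t)e^{-c\xi^2}.
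\]
We claim that $x^{-2}e^{-c/\e^2}=\bigO(\e^4)$. If $k\le2t$, this holds because $x\ge c\e$. If $2t<k\le2t+t^{2/5}$, then $t^{-1/3}\le\e\le t^{-3/10}$. In this case (\ref{seed}) and Proposition \ref{real}(iii) give $x^{-2}\le e^{Ct^{1/10}}$, whereas $\e^{-2}\ge t^{3/5}$. The claim follows, and so
\begin{equation}\label{Pint}
P_{n,k+d}=\frac{n!\,G_k(t)}{\pi t^{2n+1}}\,e^{dy_k(t)}\left(\int_Jf_d(\tau)W(\xi)d\xi+\bigO(\e^4)\right).
\end{equation}
For $d=0$ the bracket tends to $\sqrt{\pi/2}$. The same computation with $D_k$ in place of $G_k$ gives $Q_{n,k}$, with the same limit for the bracket. Hence $P_{n,k}/Q_{n,k}\sim H_k(t)$.

\medskip\noindent{\em Step 3: cancellation.}
Write $\langle f\rangle=\int_JfWd\xi\big/\int_JWd\xi$. Since $\tau-t=i\xi+\bigO(\xi^2/t)$, (\ref{W}) implies that $\langle\tau-t\rangle=\bigO(\e)$. Suppose that $f$ is analytic and $|f|\le B$ in $\mathcal D$. Cauchy's estimates give $f'(t)=\bigO(B\e)$, and
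\[
f(\tau)=f(t)+f'(t)(\tau-t)+\bigO(B\e^2\xi^2),\qquad\xi\in J.
\]
Thus $\langle f\rangle=f(t)+\bigO(B\e^2)$. We apply this to $f_{\pm1}-1$ and to $f_1+f_{-1}-2$. By (\ref{f}), the numbers $\eta_\pm=\langle f_{\pm1}\rangle-f_{\pm1}(t)$ satisfy
\[
\eta_\pm=\bigO(\e^3),\qquad \eta_++\eta_-=\bigO(\e^4).
\]
Using $f_{\pm1}(t)=1+\bigO(\e)$ once more, we find
\[
\langle f_1\rangle\langle f_{-1}\rangle=f_1(t)f_{-1}(t)+\eta_++\eta_-+\bigO(\e^4)=1-A_k(t)+\bigO(\e^4).
\]
By (\ref{Pint}), the left hand side is $1-\Delta_{n,k}+\bigO(\e^4)$.
\end{proof}

\section{Asymptotics for $\Delta_{n,k}$ in the upper tail and proof of the main results}\label{s6}

\subsection{The upper tail}

By the Robinson-Schensted correspondence, $L_n$ has the law of $\lambda_1$ under the Plancherel measure $(\dim\lambda)^2/n!$ on partitions of $n$. Let $\rho_{n,j}$ be the probability that $j$ belongs to the set $\{\lambda_i-i+1:i\ge1\}$, whose largest element is $\lambda_1$. If $n$ is replaced by a Poisson variable of mean $r$, this set is a determinantal process \cite{BOO,J01} with kernel
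\[
K_r(j,l)=\sum_{i\ge0}J_{j+i}(2\sqrt r)J_{l+i}(2\sqrt r),
\]
where $J_i$ is the Bessel function. Neumann's addition formula reads
\begin{equation}\label{Neumann}
\sum_{i\in\mathbb Z}J_i(2\sqrt r)^2z^i=\sum_{l\ge0}\frac{(rw(z))^l}{l!^2},\qquad w(z)=z-2+z^{-1}.
\end{equation}
Multiply this by $n!\,e^r$ and take the coefficient of $r^n$. The right hand side becomes $\sum_l\binom nlw^l/l!$, which is the constant term in $v$ of $(1+v)^ne^{w/v}$. Summing the coefficients of $z^i$ over $i\ge j$, we obtain
\begin{equation}\label{rho}
\rho_{n,j}=\frac1{(2\pi i)^2}\oint\!\oint I_j(z,v)\frac{dv}v\frac{dz}z,\qquad I_j(z,v)=\frac{(1+v)^ne^{w(z)/v}z^{-j}}{1-z^{-1}}.
\end{equation}
Here $z$ runs over a circle $|z|=z_0>1$, and $v$ over any circle centered at $0$, which may depend on $z$.

\begin{proposition}\label{tail}
Let $n\to\infty$ and $2\sqrt n+n^{1/5}\le k\le n-1$.
\begin{itemize}
\item[(i)] If $k/\sqrt n$ is bounded, then $\Delta_{n,k}\sim2/\sqrt{k^2-4n}$.
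\item[(ii)] If $k/\sqrt n\to\infty$ and $n-k\to\infty$, then $\Delta_{n,k}\sim2/k+1/(n-k)$.
\item[(iii)] If $n-k=l$ is fixed, then $\Delta_{n,k}\to1/(l+1)$.
\end{itemize}
\end{proposition}
\begin{proof}
Case (iii) is elementary. For a partition $\mu$ of $l$, the hook formula gives $\dim(n-l,\mu)\sim n^l\dim\mu/l!$. Hence $n!P_{n,n-l}\sim n^{2l}/l!$ for each fixed $l\ge0$, and (iii) follows.

\medskip

In cases (i) and (ii), we will find $z_0>1$ and $v_0>0$ such that, for $d\in\{-1,0,1\}$,
\begin{equation}\label{gauss}
\rho_{n,k+d}=Z\,I_{k+d}(z_0,v_0)\int_{\mathbb R^2}g(\xi)e^{-id\,\ell\cdot\xi}d\xi.
\end{equation}
Here $Z\ge c/n$, the vector $\ell\in\mathbb R^2\setminus\{0\}$ tends to $0$, and $g$ satisfies $|g(\xi)|\le Ce^{-c|\xi|^2}$ and $g(\xi)\to e^{-|\xi|^2/2}$ pointwise. All of these depend on $(n,k)$, but not on $d$. By symmetrization and dominated convergence, (\ref{gauss}) implies that
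\begin{equation}\label{rhoconc}
1-\frac{\rho_{n,k-1}\rho_{n,k+1}}{\rho_{n,k}^2}=\frac{\iint g(\xi)g(\xi')\bigl(1-\cos(\ell\cdot(\xi-\xi'))\bigr)d\xi d\xi'}{\left(\int g(\xi)d\xi\right)^2}\sim|\ell|^2.
\end{equation}

\medskip\noindent{\em Proof of (\ref{gauss}) in case (i).}
Define $\eta>0$ by $k=2\sqrt n\cosh(\eta/2)$, and let
\[
\Lambda=4\sqrt n\sinh(\eta/2)=2\sqrt{k^2-4n}\ge4n^{7/20}.
\]
Note that $k\Lambda^{-3/2}\to0$. We choose
\[
z=e^{\eta+i\theta},\qquad v=\frac2{\sqrt n}\sinh\left(\frac{\eta+i\theta}2\right)e^{i\alpha},\qquad \theta,\alpha\in[-\pi,\pi],
\]
and let $z_0,v_0$ be the values at $\theta=\alpha=0$. Then $I_k(z,v)/I_k(z_0,v_0)$ equals
\[
\exp\Bigl(\Lambda\bigl(\cos\tfrac\theta2\cos\alpha-1\bigr)+ik\bigl(2\sin\tfrac\theta2\cos\alpha-\theta\bigr)\Bigr)\cdot\frac{(1+v)^ne^{-nv}}{(1+v_0)^ne^{-nv_0}}\cdot\frac{1-z_0^{-1}}{1-z^{-1}}.
\]
Let $g$ be this function in the variable $\xi=\sqrt\Lambda\,(\theta/2,\alpha)$, extended by zero. The first factor is bounded by $e^{-c|\xi|^2}$. For fixed $\xi$ it tends to $e^{-|\xi|^2/2}$, because its phase is $\bigO(k\Lambda^{-3/2})$. The second factor is $\exp(\bigO(|\theta|+|\alpha|))$, because $v$ and its derivatives are $\bigO(n^{-1/2})$. The third factor has modulus at most $1$, and it tends to $1$ because $\theta/\eta=\bigO(\sqrt n\,\Lambda^{-3/2})$. This proves (\ref{gauss}), with $Z=1/(2\pi^2\Lambda)$ and $|\ell|^2=4/\Lambda$.

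\medskip\noindent{\em Proof of (\ref{gauss}) in case (ii).}
Let $z_0$ be the larger root of $(n-k)z+(n+k)/z=k^2-2n$, and put $v_0=(z_0-z_0^{-1})/k$. A direct computation gives
\begin{equation}\label{sad2}
\frac{z_0-z_0^{-1}}{v_0}=k,\qquad \frac{nv_0}{1+v_0}=\frac{w(z_0)}{v_0}.
\end{equation}
Put $a=z_0/v_0$, $b=v_0/(1+v_0)$, and $\sigma^2=nb(1-b)$. Since $k^2/n\to\infty$,
\[
z_0\sim\frac{k^2}{n-k}\to\infty,\qquad v_0\sim\frac k{n-k},\qquad a\sim k,\qquad\sigma^2\sim\frac{k(n-k)}n\to\infty.
\]
We choose $v=v_0e^{i\alpha}$ and $z=z_0e^{i(\psi+\alpha)}$, with $\psi,\alpha\in[-\pi,\pi]$, and write $E(\psi)=e^{i\psi}-1-i\psi$. The terms linear in $\psi$ and $\alpha$ cancel by (\ref{sad2}), so that $I_k(z,v)/I_k(z_0,v_0)$ equals
\[
e^{aE(\psi)}\cdot\left((1-b+be^{i\alpha})e^{-ib\alpha}\right)^n\cdot\exp\left(-\frac{2E(-\alpha)}{v_0}+\frac{E(-\psi-2\alpha)}{z_0v_0}\right)\cdot\frac{1-z_0^{-1}}{1-z^{-1}}.
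\]
Let $g$ be this function in the variable $\xi=(\sqrt a\,\psi,\sigma\alpha)$, extended by zero. The first two factors are characteristic functions of a centered Poisson law and a centered binomial law. Their product is bounded by $e^{-c|\xi|^2}$ and tends to $e^{-|\xi|^2/2}$. Since $1/v_0=o(\sigma^2)$ and $\sigma^2=\bigO(a)$, the exponent in the third factor is $o(1)|\xi|^2$, uniformly. The last factor tends to $1$ uniformly. This proves (\ref{gauss}), with
\[
Z=\frac1{4\pi^2\sigma\sqrt a},\qquad|\ell|^2=\frac1a+\frac1{\sigma^2}\sim\frac2k+\frac1{n-k}.
\]

\medskip\noindent{\em Comparison of $\rho_{n,j}$ with $P_{n,j}$.}
Let $j\in\{k-1,k,k+1\}$. The difference $\rho_{n,j}-P_{n,j}$ is the probability that the set contains both $j$ and a larger point. The Poisson variable equals $n$ with probability $e^{-r}r^n/n!$, and the kernel is real and symmetric. For every $r>0$ we therefore have
\begin{equation}\label{two}
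0\le\rho_{n,j}-P_{n,j}\le\frac{n!\,e^r}{r^n}K_r(j,j)\sum_{l>j}K_r(l,l).
\end{equation}
For $z>1$, (\ref{Neumann}) gives
\begin{equation}\label{chernoff}
K_r(l,l)\le\frac{z^{-l}}{1-z^{-1}}e^{2\sqrt{rw(z)}}.
\end{equation}
Take $r=n/(1+v_0)$. We first use (\ref{chernoff}) with $z=z_0$, together with $2\sqrt{rw}\le rv_0+w/v_0$ and (\ref{gauss}). This gives
\[
\frac{n!\,e^r}{r^n}K_r(j,j)\le\frac{n!\,e^n}{n^n}I_j(z_0,v_0)\le Cn^{3/2}\rho_{n,j}.
\]
Next we use (\ref{chernoff}) with $\log z=n^{-1/6}$. Since $r\le n$, we have $2\sqrt{rw(z)}\le2\sqrt n\log z+C$, and so
\[
\sum_{l>j}K_r(l,l)\le Cn^{1/3}e^{-(k-2\sqrt n)n^{-1/6}}\le Cn^{1/3}e^{-n^{1/30}}.
\]
By (\ref{two}), $P_{n,j}=\rho_{n,j}(1+\bigO(n^{-2}))$. Since $|\ell|^2\ge c/n$, it follows from (\ref{rhoconc}) that $\Delta_{n,k}\sim|\ell|^2$. This proves (i) and (ii).
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Suppose that (\ref{main1}) fails for every choice of $n_0$ and $c$. Then there is a sequence of pairs $(n,k)$ with $n\to\infty$ and $\limsup k\Delta_{n,k}\le0$. We are free to pass to subsequences.

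If $k\ge2\sqrt n+n^{1/5}$ along a subsequence, then a further subsequence falls under one of the three cases of Proposition \ref{tail}. In each of them $\liminf k\Delta_{n,k}>0$, a contradiction.

Otherwise we define $t$ by (\ref{saddle}), and we may assume that $k/t\to\gamma\in[0,2]$. Proposition \ref{left} rules out $\gamma<2$. If $\gamma=2$, then $\Delta_{n,k}=A_k(t)+\bigO(\e_k^4)$ by Proposition \ref{depo}. We may assume that $s_k=(k-2t)/t^{1/3}$ has a limit in $[-\infty,+\infty]$.
\begin{itemize}
\item If the limit is $-\infty$ or finite, Propositions \ref{kappa} and \ref{margin} give $A_k\ge c\e_k^2$. Since $\e_k\to0$, we obtain $\Delta_{n,k}\ge ct^{-2/3}$ eventually.
\item If the limit is $+\infty$, then $A_k\ge c/t$. On the other hand $\e_k^4\le t^{-6/5}$, because $k\le2t+t^{2/5}$. Hence $\Delta_{n,k}\ge c/t$ eventually.
\end{itemize}
Since $k\sim2t$, both cases give a contradiction. This proves (\ref{main1}).

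\medskip

Now let $(k-2\sqrt n)/n^{1/6}\to s$. By Proposition \ref{edge}, $y_k(\sqrt n+1)\to0$. Thus (\ref{mbound}) gives $m_k(\sqrt n+1)>n$ for large $n$, and so $\sqrt n\le t\le\sqrt n+1$. It follows that $s_k\to s$. Propositions \ref{depo} and \ref{margin}(ii) then yield (\ref{main2}), and the bound $\kappa\ge q^2$ is Proposition \ref{kappa}. \qed

\subsection{Proof of Corollary \ref{cor}}

A positive log-concave sequence is unimodal. If $(k-2\sqrt n)/n^{1/6}\to s$, then Propositions \ref{depo} and \ref{edge}, together with (\ref{BDJ}), give
\[
n^{1/6}P_{n,k}\to p(s)F(s)=F'(s).
\]
The convergence in the corollary is therefore uniform on bounded sets of $s$. Since $\kappa>0$, the density $F'$ is strictly log-concave. It has a unique maximizer $s_*$ and tends to $0$ at $\pm\infty$. Unimodality of $P_{n,k}$ now locates the modes and extends the uniform convergence to all $k$. \qed

\end{document}
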